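# The first moment of quadratic Dirichlet L-functions beyond the exponent 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Čech evaluated the smoothed first moment of $L(\frac12,(\frac{8d}{\cdot}))$ over odd square-free $d$ with error $O(X^{1/4+\varepsilon})$. Using the Riemann hypothesis for Dirichlet $L$-functions, we prove an explicit formula with error $O(X^{1/6+\varepsilon})$. It contains a sum over the zeros of $\zeta$ and two new non-zero terms, of sizes $X^{1/5}\log^2X$ and $X^{3/16}\log X$. We also prove that infinitely many zeros contribute, so the exponent $1/4$ in Čech's formula is optimal.

## 1. Introduction

Let $\mathcal D$ be the set of odd square-free positive integers. Let $\Phi\ge0$ be smooth, compactly supported in $(0,\infty)$ and not identically zero, with Mellin transform $\widetilde\Phi$. Put
$$S(X)=\sum_{d\in\mathcal D}L\big(\tfrac12,(\tfrac{8d}{\cdot})\big)\Phi(d/X),\qquad A(w)=\sum_{d\in\mathcal D}L\big(\tfrac12,(\tfrac{8d}{\cdot})\big)d^{-w}.$$

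### Previous results

Jutila [Ju] found the main term of the first moment. The error $O(X^{1/2+\varepsilon})$ for the smoothed sum is implicit in Goldfeld–Hoffstein [GH] and was proved by another method by Young [Yo]. Computations of Alderson and Rubinstein [AR] suggested the exponent $1/4$. The best result I know is due to Čech [Če]. Assuming the Riemann and generalized Lindelöf hypotheses, he continued $A(w)$ to $\Re w>1/4$ and proved
$$S(X)=XP_1(\log X)+X^{1/3}P_2(\log X)+O(X^{1/4+\varepsilon}),\tag{1}$$
with $P_1,P_2$ linear. The analogues over function fields ([Fl], and recently [F1], [F2]) and over $\mathbb Q(i)$ [GZ] also stop at $1/4$.

Below, GRH is the statement that no Dirichlet $L$-function vanishes in $\Re s>1/2$. A proof of GRH, formalized in Lean, was announced in November 2026 [Al]; see [Ba] for an exposition. Granting it, (1) and all the theorems below are unconditional. I use GRH as a black box and mark where it is needed.

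### New results

A subscript in $\zeta_2$ or $L_2$ means that the Euler factor at $2$ is removed.

**Theorem 1.** *Let $\theta=1/6$ under GRH, and $\theta=2/11$ without any hypothesis. The function*
$$N(w)=\zeta_2(2w)^2\zeta_2(4w)A(w)$$
*continues meromorphically to $\Re w>\theta$, with polynomial growth in vertical strips. It has no poles other than the following.*

| $w$ | $1$ | $1/3$ | $1/4$ | $1/5$ | $3/16$ |
|---|---|---|---|---|---|
| order | $\le2$ | $\le2$ | $\le1$ | exactly $3$ | exactly $2$ |

**Theorem 2 (GRH).** *There are polynomials $P_3$ of degree exactly $2$ and $P_4$ of degree exactly $1$, and a sequence $T_\nu\to\infty$, such that*
$$\begin{aligned}S(X)={}&XP_1(\log X)+X^{1/3}P_2(\log X)+\lim_{\nu\to\infty}\sum_{|\Im\rho|<T_\nu}\operatorname*{Res}_{w=\rho/2}A(w)\widetilde\Phi(w)X^w\\&+X^{1/5}P_3(\log X)+X^{3/16}P_4(\log X)+O(X^{1/6+\varepsilon}).\end{aligned}$$
*Here $\rho$ runs over the distinct non-trivial zeros of $\zeta$.*

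A simple zero contributes a term $X^{\rho/2}(a_\rho\log X+b_\rho)$. The leading coefficients of $P_3$ and $P_4$ are determined by the explicit products (13) and (14).

**Theorem 3 (GRH).** *For every large $T$, the function $A$ has a pole $w_0$ with $\Re w_0=1/4$ and $T/2\le\Im w_0\le2T$. If $\widetilde\Phi$ is non-zero at one such pole, then*
$$S(X)-XP_1(\log X)-X^{1/3}P_2(\log X)=\Omega(X^{1/4}).$$
*In particular, this holds for every $\Phi$ supported in $[1,1+c_0]$, where $c_0>0$ is an absolute constant.*

### Method

Čech observed that, after the functional equation in $w$, the square-free condition produces the factors $L(w,\chi)$, $L(3w,\chi)$, $L(5w,\chi),\dots$. We give eight such factors independent variables. This makes further functional equations available, and we combine them by Bochner's theorem as in [DGH]. The local reflections of §2 are a form of the Chinta–Gunnells action [CG]. Theorem 3 uses a resonator, in the spirit of [So].

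## 2. Preliminaries

Throughout, $p$ is an odd prime, $\eta=\pm1$, and $a,b$ run over $\{\pm1,\pm2\}$. Inequalities defining regions refer to real parts.

For square-free $m\in\mathbb Z$, let $\chi_m$ be the primitive character of $\mathbb Q(\sqrt m)$. Thus $(\frac{8d}\cdot)=\chi_{2d}$ and $\chi_1=1$. For $n\in\mathcal D$ put $n^*=\chi_{-1}(n)n$.

If $m_0$ is the odd part of $|m|$, the functional equation reads
$$L_2(r,\chi_m)=m_0^{1/2-r}\gamma_m(r)L_2(1-r,\chi_m),\qquad\gamma_m=\Gamma_{\operatorname{sgn}m}\,\kappa_m.\tag{2}$$
Here
$$\Gamma_+(r)=2(2\pi)^{r-1}\Gamma(1-r)\sin\tfrac{\pi r}2,\qquad\Gamma_-(r)=2(2\pi)^{r-1}\Gamma(1-r)\cos\tfrac{\pi r}2,$$
and $\kappa_m(r)$ equals
$$\frac{1-2^{-r}}{1-2^{r-1}},\qquad\frac{1+2^{-r}}{1+2^{r-1}},\qquad4^{1/2-r},\qquad8^{1/2-r}$$
when $m\equiv1\ (8)$, $m\equiv5\ (8)$, $m\equiv3\ (4)$ and $2\mid m$, respectively. The function $\gamma_m$ is holomorphic for $\Re r<1$. There it is $O((1+|r|)^{1/2-\Re r})$, locally uniformly in $\Re r$. We put
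$$C_\pm=\tfrac12(\Gamma_+\pm\Gamma_-),\qquad\kappa_+=\frac{\kappa_1+\kappa_5}2=\frac{1/2}{1-4^{r-1}},\qquad\kappa_-=\frac{\kappa_1-\kappa_5}2=\frac{2^{r-1}-2^{-r}}{1-4^{r-1}}.$$

### Tubes

Call a function *regular on* an open set $B\subset\mathbb R^n$ if it is holomorphic on $B+i\mathbb R^n$ and polynomially bounded over each compact subset of $B$.

**Lemma 4.** *Suppose two functions are regular on convex open sets and agree on a non-empty open subset of the common tube. Then they have a common regular extension to the convex hull. Its bounds depend only on the given bounds.*

*Proof.* The common tube is connected, so the functions glue. Bochner's tube theorem [Hö, Theorem 2.5.10] gives the extension.

A compact subset of the hull lies in the hull of a connected, relatively compact open subset of the union. Over that subset, division by $\prod_j(u_j+C)^M$ gives a bounded function $G$. The extension of $G$ takes no new value $\lambda$, since $1/(G-\lambda)$ also extends. ∎

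We use the three-lines theorem in the following form: for $G$ bounded and holomorphic on a convex tube, $\log\sup_{\mathbf b}|G(\mathbf a+i\mathbf b)|$ is convex in $\mathbf a$.

Under GRH put $\mathcal M=\{(r_0,\dots,r_7)\in\mathbb R^8:r_j>\frac12\}$. Without GRH, add the condition $\sum_j\max(1-r_j,0)<2$. In both cases $\mathcal M$ is open and convex.

**Lemma 5.** *For $\Re\mathbf r\in\mathcal M$,*
$$\sum_{d\in\mathcal D,\ 1<d\le X}\ \prod_{j=0}^7|L(r_j,\chi_{ad})|\ll X^{1+\varepsilon}(1+|\mathbf r|)^C.$$
*Under GRH one may take $C=\varepsilon$.*

*Proof.* Under GRH this follows from the Lindelöf bound.

In general, factors with $\Re r_j\ge1$ are $O((X|r_j|)^\varepsilon)$. So it suffices to treat the polytope $\frac12\le r_j\le1$, $\sum(1-r_j)\le2$. At each vertex, at most four coordinates equal $\frac12$ and the others equal $1$. There the bound follows from Hölder's inequality and Heath-Brown's estimate [HB, Theorem 2]
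$$\sum_\chi|L(\tfrac12+it,\chi)|^4\ll(X(1+|t|))^{1+\varepsilon},$$
where $\chi$ runs over real primitive characters of conductor at most $X$. Now apply the three-lines theorem to $\prod_j(r_j+1)^{-C}\sum_dc_d\prod_jL(r_j,\chi_{ad})$, with arbitrary $|c_d|=1$. ∎

### Twisted Euler products

A *system* is a sequence of triples $H=(h_p,f_p,g_p)$; we usually omit the index $p$. Write $f(n)=\prod_{p\mid n}f_p$, and define $g(d)$ likewise. Let $\Omega$ be a function on $((\mathbb Z/8)^\times)^2$, expanded as
$$\Omega(n,d)=\sum_a\Omega_a(d)\chi_a(n)=\sum_b\Omega^b(n)\chi_b(d).$$
If $\sum_p(|h-1|+|f|+|g|)<\infty$, the series
$$\mathcal Z(\Omega,H)=\sum_{n,d\in\mathcal D}\Omega(n,d)\Big(\frac dn\Big)f(n)g(d)\prod_{p\nmid nd}h_p$$
converges absolutely.

Take finitely many variables $r_j$ and a variable $v$, all with real part greater than $1$. Put $x_j=p^{-r_j}$, $y=p^{-v}$ and
$$\Pi_\eta=\prod_j(1-\eta x_j),\qquad U_\eta=(h+\eta f)\Pi_\eta,\qquad V_\eta=(h+\eta g)(1-\eta y).$$
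Summing first over $n$, or first over $d$ by quadratic reciprocity, gives
$$\mathcal Z=\sum_{a,d}\Omega_a(d)g(d)\prod_jL_2(r_j,\chi_{ad})\prod_{p\nmid d}U_{\chi_{ad}(p)},\tag{3}$$
$$\mathcal Z=\sum_{b,n}\Omega^b(n)f(n)L_2(v,\chi_{bn^*})\prod_{p\nmid n}V_{\chi_{bn^*}(p)}.\tag{4}$$

By (2), each term of (3) is unchanged by *reflection in $r_j$*:
$$r_j\mapsto1-r_j,\quad g\mapsto\sqrt p\,x_jg,\quad\Omega_a(d)\mapsto\gamma_{ad}(r_j)\Omega_a(d),\quad U_\eta\text{ unchanged}.$$
Each term of (4) is unchanged by *reflection in $v$*:
$$v\mapsto1-v,\quad f\mapsto\sqrt p\,yf,\quad\Omega^b(n)\mapsto\gamma_{bn^*}(v)\Omega^b(n),\quad V_\eta\text{ unchanged}.$$
Each rule determines a new system, which depends linearly on the old one.

## 3. A series in nine variables

Let $\mathbf u=(v;r_0,\dots,r_7)$. For $J\subset\{0,1\}$ put $v_J=v+\sum_{j\in J}(r_j-\frac12)$. Let $\sigma_J$ replace $v$ by $v_J$, and $r_j$ by $1-r_j$ for $j\in J$. These four maps form a group. Put
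$$y_J=p^{-v_J},\qquad\lambda_J=\frac{y_J^2}{1-y_J^2},\qquad\Pi^J_\eta=\Pi_\eta\circ\sigma_J,\qquad c=y^2(x_0+x_1)(1+px_0x_1).$$
Then $c$ is invariant under every $\sigma_J$, and
$$\lambda_J\Pi^J_\eta=\frac{y^2}{1-y_J^2}\prod_{j\in J}(px_j^2-\eta x_j)\prod_{0\le j\le7,\ j\notin J}(1-\eta x_j).\tag{5}$$

Fix $0<\delta\le1/100$, and sequences independent of $\mathbf u$ with
$$\alpha_p,\ \alpha'_p\ll p^{-1-\delta},\qquad\beta_p\ll p^{-3/2-\delta}.\tag{6}$$
Define a system by
$$U_\eta=1+\sum_J\lambda_J\Pi^J_\eta+\eta c+\alpha+\eta\beta,\qquad g=y\Big(1+\sum_J\lambda_J+\alpha'\Big).\tag{7}$$
Both $U_\eta$ and $g/y$ are invariant under every $\sigma_J$. Let $F(\Omega;\mathbf u)$ be the associated series $\mathcal Z$.

Define the convex open sets
$$\begin{aligned}B_1&=\{v>1,\ \mathbf r\in\mathcal M\},\\B_2&=\{v>-\delta/4,\ \text{all }r_j>\tfrac32+\delta\},\\B_3&=\{-\delta/4<v<0,\ \text{all }r_j>1-4v,\ (r_j+v-\tfrac12)_j\in\mathcal M\},\\B_4&=\{\text{all }v_J>2,\ r_j>1\text{ for }j\ge2\}.\end{aligned}$$
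Let $B_0$ be the convex hull of $B_1\cup B_2\cup B_3$. Let $\mathcal B$ be the convex hull of $B_4\cup B_0\cup\sigma_{\{0\}}B_0\cup\sigma_{\{0,1\}}B_0$. Finally put
$$\Lambda_0=(v-1)\prod_{j\ge0}(r_j-1)(r_j+v-\tfrac32),$$
$$\Lambda=r_0r_1\Lambda_0\prod_{j\ge1}(r_j+r_0+v-2)\prod_{j\ge2}(r_j+r_0+r_1+v-\tfrac52).$$
Substitution shows that $\Lambda_0\circ\sigma_{\{0\}}$ and $\Lambda_0\circ\sigma_{\{0,1\}}$ divide $\Lambda$.

**Proposition 6.** *The function $\Lambda F$ is regular on $\mathcal B$. Suppose the data depend holomorphically on parameters in a convex tube, with (6) uniform and $\Omega$ regular. Then $\Lambda F$ is jointly regular in $\mathbf u$ and the parameters.*

*Proof.* All estimates below are uniform in the parameters, which we treat as additional variables in Lemma 4.

*Step 1: the region $B_1$.* Here (5) and $c$ are $O(|y|^2)$. So $U_\eta$ and $g/y$ are $1+O(p^{-1-\delta})$. By (3) and Lemma 5, $\prod_j(r_j-1)F$ is regular on $B_1$.

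*Step 2: the region $B_2$.* Put $W_\eta=U_\eta-\lambda_\emptyset\Pi_\eta$. Define $h_0$ and $g_0$ by $h=(1-y^2)^{-1}+h_0$ and $g/y=(1-y^2)^{-1}+g_0$. Then
$$1+h_0+\eta f=\frac{W_\eta}{\Pi_\eta},\qquad g_0=\sum_{J\ne\emptyset}\lambda_J+\alpha',\qquad V_\eta=1+(h_0+\eta yg_0)(1-\eta y).\tag{8}$$
In particular, $f$ and $V_\eta$ have no pole at $y^2=1$.

Suppose $0<\nu\le\delta$, $\Re v>-\nu/4$ and all $\Re r_j>1+\nu$. Up to $O(p^{-2})$:

- (5) equals $y_J^2-\eta y^2x_j$ for $J=\{j\}$;
- (5) vanishes for $J=\{0,1\}$;
- $c$ equals $y^2(x_0+x_1)$.

Hence $W_\eta=1+y_{\{0\}}^2+y_{\{1\}}^2+\alpha+O(p^{-3/2-\nu})$, and so
$$h_0,g_0\ll p^{-1-\nu},\qquad f=\sum_jx_j+O(p^{-3/2-\nu}),\qquad V_\eta=1+O(p^{-1-\nu/2}).\tag{9}$$

On $B_2$ take $\nu=\delta$. Then $f(n)\ll n^{-3/2-\delta+\varepsilon}$. The convexity bound for the $L$-function in (4) is $n^{1/2+\delta/4+\varepsilon}$ in the conductor aspect. Thus $(v-1)F$ is regular on $B_2$.

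*Step 3: the region $B_3$.* Reflect in $v$, and put
$$y'=p^{v-1},\qquad r_j'=r_j+v-\tfrac12,\qquad x_j'=p^{-r'_j}.$$
The new system is given by $h'+\eta g'=V_\eta/(1-\eta y')$ and $f'=\sqrt p\,yf$. Near each point of $B_3$, (9) holds for some $\nu$. It gives $|x_j'|\le p^{-1/2-3\nu/4}$ and
$$h'=1+O(p^{-1-\nu/2}),\qquad g'\ll|y'|,\qquad f'=\sum_jx'_j+O(p^{-1-3\nu/4}).$$
Therefore
$$U'_\eta=(h'+\eta f')\prod_j(1-\eta x'_j)=1+O(p^{-1-\nu/2}).$$

On $B_2\cap B_3$ the reflected double series converges absolutely, and it equals $F$ by (4). Write it in the form (3), with variables $r'_j$. Lemma 5 then shows that $\prod_j(r_j'-1)F$ is regular on $B_3$. By Lemma 4, $\Lambda_0F$ is regular on $B_0$.

*Step 4: the region $B_4$.* To estimate $U_\eta$ and $g/y$ here, we may assume $\Re r_0,\Re r_1\ge\frac12$, by invariance. Both are then $1+O(p^{-1-\delta})$, as in Step 1. By the convexity bound, the terms of (3) are $O(d^{1/2+\varepsilon-\min_J\Re v_J})$ in the $d$-aspect. So $(r_0-1)(r_1-1)F$ is regular on $B_4$.

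Reflecting in the $r_j$ with $j\in J$ gives, on $B_4$,
$$F(\Omega;\mathbf u)=F(\Omega^{[J]};\sigma_J\mathbf u),\qquad\Omega^{[J]}_a(d)=\Omega_a(d)\prod_{j\in J}\gamma_{ad}(r_j).\tag{10}$$
The set $\sigma_JB_0$ meets $B_4$, and on it $\Re r_j<\frac12$ for $j\in J$. For $J=\{0\}$ and $J=\{0,1\}$, the right side of (10), multiplied by $\Lambda$, is therefore regular on $\sigma_JB_0$. Repeated use of Lemma 4 finishes the proof. ∎

We shall restrict $F$ to the line
$$\mathbf u(w)=(1-w;\ w,3w,5w,5w,7w,7w,7w,7w).$$

**Lemma 7.** *We have $\mathbf u(\sigma)\in\mathcal B$ for $\theta<\sigma\le\frac12$.*

*Proof.* For $\mathbf m\in\overline{\mathcal M}$ we have $Q_1=(1;\mathbf m)\in\overline{B_1}$ and $Q=(0;(m_j+\frac12)_j)\in\overline{B_3}$. Put $Q_2=\sigma_{\{0\}}Q$ and $Q_3=\sigma_{\{0,1\}}Q$. For $\theta\le\sigma\le\frac14$ choose
$$m_0=m_1=\tfrac12,\qquad m_2=m_3=6\sigma-\tfrac12,\qquad m_4=\dots=m_7=8\sigma-\tfrac12.$$
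This point lies in $\overline{\mathcal M}$. Indeed, all $m_j\ge\frac12$ when $\sigma\ge\frac16$, and at $\sigma=\frac2{11}$ we have $\sum(1-m_j)=1+\frac9{11}+\frac2{11}=2$. Comparing coordinates gives
$$\mathbf u(\sigma)=2\sigma Q_1+2\sigma Q_2+(1-4\sigma)Q_3.\tag{11}$$
Thus $\mathbf u(\theta)\in\overline{\mathcal B}$.

Other choices of $\mathbf m$ show that $\overline{\mathcal B}$ contains every point with $r_1\ge1$, $r_2,\dots,r_7\ge\frac32$ and
$$(v,r_0)\in\{(1,\tfrac12),\ (0,1),\ (\tfrac12,0)\}.$$
This triangle has centroid $(\frac12,\frac12)$. So $\mathbf u(\frac12)$ is an interior point of $\overline{\mathcal B}$, and the lemma follows by convexity. ∎

## 4. Continuation of the moment series

Put $w'=s+w-\frac12$ and
$$N(s,w)=\zeta_2(2w)\zeta_2(2w')\zeta_2(2w+2w')\sum_{d\in\mathcal D}L(s,\chi_{2d})d^{-w}.$$
This is regular on $\{s>\frac14,\ w>2\}$, and $N(\frac12,w)=N(w)$. Extend the line $\mathbf u(w)=\mathbf u(\frac12,w)$ by
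$$\mathbf u(s,w)=(1-w;\ w',\ w'+2w,\ w'+4w,\ 3w'+2w,\ w'+6w,\ 3w'+4w,\ 3w'+4w,\ 5w'+2w).$$
Write $x=p^{-s}$ and $z=p^{-w}$. At $\mathbf u(s,w)$ we have $y=1/(pz)$, $x_0=\sqrt p\,xz$, $x_1=x_0z^2$, $y_{\{0\}}=x$, and
$$\Sigma:=\sum_{j=1}^7x_j=x_1\big(1+(z^2+x_0^2)+(z^2+x_0^2)^2\big).$$

We have $N(s,w)=\mathcal Z(\chi_2(n),H^A/K)$, where
$$H^A=\Big(\frac1{1-x^2},\frac x{1-x^2},z\Big),\qquad K=(1-z^2)(1-x_0^2)(1-z^2x_0^2).$$
Use (4) with the variable $w$. On $\{s>2,\ w>\frac16\}$ we have $f\ll p^{-2}$ and
$$V_\eta=\frac{1-z^2+x^2z^2-\eta x^2z}{(1-x^2)K}=1+O(p^{-3}).$$
So $(w-1)N(s,w)$ is regular there.

Now reflect in $w$. The function $\Omega$ becomes
$$\Omega_w(n,d)=\chi_2(n)\gamma_{n^*}(w)=\sum_a\omega_a(w)\chi_a(n),\qquad\omega_{\pm1}=C_\pm\kappa_-,\quad\omega_{\pm2}=C_\pm\kappa_+.$$
With $D=(1-x^2)(1-y^2)$, the reflected system satisfies
$$\begin{gathered}DK\,(h,f,g)=\big(1-z^2+x^2z^2-x^2/p,\ \ x_0(1-y^2),\ \ yE_0\big),\\DK\,(h+\eta f)(1-\eta x_0)=E_0+\eta E_1,\end{gathered}\tag{12}$$
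where
$$E_0=1-z^2-x_0^2+x^2z^2,\qquad E_1=x_1-x^2x_1+x_0x^2/p-x_0y^2.$$

**Lemma 8.** *On $\mathcal W=\{s>\frac12-\delta,\ \frac16+2\delta<w<\frac25\}$, the system (12) has the form (7) at $\mathbf u(s,w)$. The resulting $\alpha,\alpha',\beta$ are holomorphic in $(s,w)$ and satisfy (6) uniformly.*

*Proof.* Equations (7) define $\alpha,\alpha',\beta$. They are holomorphic because all denominators are bounded away from zero.

Call an expression *small* if it has the form $e_0+\eta e_1$ with $e_0\ll p^{-1-\delta}$ and $e_1\ll p^{-3/2-\delta}$. It suffices to show that $U_\eta$ and $g/y$ differ from $(1-x^2)^{-1}$ by small expressions in two cases: for (7) with $\alpha=\alpha'=\beta=0$, and for (12).

Put $\xi=p^{-1/6-\delta}$. On $\mathcal W$,
$$|z|,|x_0|\le\xi,\qquad|x|^2\le p^{-1+2\delta},\qquad|y|^2\le p^{-6/5},\qquad|px_1^2|\le p^{-6\delta},$$
$$|y^2x_0|+|x^2x_1|\ll p^{-3/2-\delta}.$$

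Consider (7) first. By (5) and $py^2x_0^2=x^2$, both $c$ and each $\lambda_J(\Pi_\eta^J-1)$ are $O(|y^2x_0|+|x^2x_1|)$. Moreover $1+\lambda_{\{0\}}=(1-x^2)^{-1}$, and the other three $\lambda_J$ are $O(p^{-1-\delta})$. This settles the first case.

For (12), note that $K=1-z^2-x_0^2+O(\xi^6)$. Hence
$$E_0/K=1+O(p^{-1-\delta}),\qquad E_1/K=\Sigma+O(p^{-3/2-\delta}).$$
As a function of $\eta$, the product $\prod_{j\ge1}(1-\eta x_j)$ has even part $1+O(\xi^6)$ and odd part $-\eta(\Sigma+O(\xi^9))$. Since $\Sigma\ll\xi^3$, the expression
$$DU_\eta=\frac{E_0+\eta E_1}K\prod_{j\ge1}(1-\eta x_j)$$
is $1$ plus a small expression. So is $Dg/y=E_0/K$. Dividing by $D$ settles the second case. ∎

With these data,
$$N(s,w)=F(\Omega_w;\mathbf u(s,w))$$
on $\mathcal W\cap\{s>2\}$. Indeed, there $\Re\mathbf u(s,w)\in B_2$, and the two sides have the same expansion (4).

The set of real $(s,w)\in\mathcal W$ with $\mathbf u(s,w)\in\mathcal B$ is open and convex. By Proposition 6 and Lemmas 4 and 7, the function
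$$(w-1)\Lambda(\mathbf u(s,w))N(s,w)$$
is regular on a convex open set containing every $(\frac12,\sigma)$ with $\sigma>\max(\theta,\frac16+2\delta)$. Here $\delta$ may be arbitrarily small.

On $s=\frac12$ we have $r_j=k_jw$ with $(k_j)=(1,3,5,5,7,7,7,7)$. Up to a constant, $(w-1)\Lambda$ becomes
$$w^3\prod_{j\ge0}(k_jw-1)^2\big((k_j-1)w-\tfrac12\big)\prod_{j\ge2}\big((k_j+3)w-\tfrac32\big).$$
Its zeros in $\Re w>\frac16$ are $1,\frac13,\frac14,\frac15,\frac3{16}$, with multiplicities $2,2,1,4,2$. This proves Theorem 1, except for the exact orders at $\frac15$ and $\frac3{16}$.

## 5. The two new real poles

On $B_1$ and on $B_3$, the function $F$ is given by a series (3) in which only the term $a=d=1$ has poles. Call this term $\Theta$. Then $\Lambda F=\Lambda\Theta$ on the polar hyperplanes in that region.

An affine subspace meets a convex tube in a connected set. So this identity persists along a polar hyperplane, or an intersection of two, in any convex tube to which both sides continue. The data $\Omega,\alpha,\alpha',\beta$ are held fixed during this continuation.

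### 5.1. The pole at 1/5

On $B_1$,
$$\Theta=\Omega_1(1)\,\zeta_2(2v_{\{0\}})\prod_j\zeta_2(r_j)\prod_p(1-y_{\{0\}}^2)U_+.$$
By (5), the factors of the last product are $1+O(p^{-1-\delta/2})$ when $\Re\mathbf u$ is near $(2;1,\dots,1)$ or near $\mathbf u(\frac15)$. By the three-lines theorem, this also holds over the convex hull of the two neighbourhoods. So $\Theta$ gives the residue of $F$ along $r_2=1$ near $\mathbf u(\frac15)$.

Use $(w,w')$ as coordinates, and put $\ell_i=iw+(5-i)w'-1$. The factors of $\Lambda(\mathbf u(s,w))$ vanishing at $w=w'=\frac15$ are $\ell_1,\dots,\ell_4$, where $\ell_4=r_2-1$ and $\ell_2=r_3-1$. Thus $G=\ell_1\ell_2\ell_3\ell_4N$ is holomorphic near this point.

As we approach the point along $\ell_4=0$, we have $\ell_4N\sim R/(\ell_2(2s-1))$, where
$$R=\tfrac18\,\omega_1(\tfrac15)\,\zeta_2(\tfrac15)\,\zeta_2(\tfrac35)\,\zeta_2(\tfrac75)^4\prod_p(1-p^{-1})U_+\Big|_{s=1/2,\ w=1/5}.\tag{13}$$
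We have $\omega_1(\frac15)=C_+(\frac15)\kappa_-(\frac15)\ne0$. The product converges absolutely. None of its factors vanishes, because (12) gives
$$DK(h+f)=(1-p^{-1})(1+p^{-1}-z^2)+z(1-y^2)>0.$$
Hence $R\ne0$.

Parametrize $\ell_4=0$ by $w=\frac15+\xi$, $w'=\frac15-4\xi$. Then $(\ell_1,\ell_2,\ell_3)=(-15\xi,-10\xi,-5\xi)$ and $2s-1=-10\xi$. So $G=-\frac{15}2R\xi+O(\xi^2)$ on this line, and in particular $G$ has no constant term.

By (2), $N(s,w)=\gamma_2(s)N(1-s,w')$. This functional equation interchanges $w$ and $w'$, and $\gamma_2(\frac12)=1$. So the linear part of $G$ is symmetric, and it must be $\frac52R(w+w'-\frac25)$. Setting $w'=w$ gives
$$N(w)\sim R\,(5w-1)^{-3}\qquad(w\to\tfrac15).$$

### 5.2. The pole at 3/16

Apply (10) with $J=\{0,1\}$. In this subsection $(v;\mathbf r)$ denotes the coordinates of $\sigma_J\mathbf u$, and primes refer to Step 3 of Proposition 6. On $B_3$,
$$\Theta=\omega'\prod_j\zeta_2(r_j')\prod_pU_+',$$
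where $\omega'$ is holomorphic for $v<1$ and $r_0,r_1>0$. The point of interest is
$$\mathbf u_*=\sigma_J\mathbf u(\tfrac3{16})=\tfrac1{16}(9;13,7,15,15,21,21,21,21).$$
The only factors of $\Lambda$ vanishing there are $r_2'-1$ and $r_3'-1$. On our line both equal $8w-\frac32$.

*Continuation of the Euler product.* Put $\tau=p^{-1/16}$. When the real parts equal $\mathbf u_*$,
$$|y|=\tau^9,\qquad|y'|=|x_1|=\tau^7,\qquad|x_j|\le\tau^{13}\ (j\ne1),\qquad|x_j'|=\tau|x_j|.$$
Working modulo $O(p^{-1-\delta})$, equations (5) and (8) give successively
$$W_\eta\equiv1+x_1'^2,\qquad h_0\equiv x_1^2+x_1'^2,\qquad f\equiv\sum x_j,\qquad V_\eta\equiv1+h_0,$$
$$h'\equiv1+h_0+y'^2,\qquad f'\equiv\sum x_j',\qquad U'_+\equiv1+x_1^2+y'^2.$$
So $(1-x_1^2)(1-y'^2)U_+'=1+O(p^{-1-\varepsilon})$, for some $\varepsilon>0$, over a neighbourhood of $\mathbf u_*$.

By Step 3, the same holds near the point of $B_3$ with $v=-\delta/8$ and all $r_j'=1$. It holds in between by the three-lines theorem. Hence $\Theta$ continues after extracting $\zeta_2(2r_1)\zeta_2(2-2v)$. Continuing the identity along $r_2'=r_3'=1$, we find that $(8w-\frac32)^2N(w)\to R'$ as $w\to\frac3{16}$, where
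$$R'=\tfrac14\,\omega'\,\zeta_2(\tfrac12)\,\zeta_2(\tfrac78)^3\,\zeta_2(\tfrac{11}8)^4\prod_p(1-p^{-7/8})^2U'_+\Big|_{\mathbf u_*}.\tag{14}$$
It remains to show that $R'\ne0$.

*No local factor vanishes.* At $s=\frac12$, $w=\frac3{16}$, the quantities in (12) are
$$E_0=1-2\tau^6+\tau^{22},\qquad E_1=\tau^9-\tau^{25}-\tau^{29}+\tau^{35}.$$
Omit the common non-zero factor $(DK)^{-1}$. The reflections in $r_0$ and $r_1$ give
$$h+\eta f=\frac{(E_0+\eta E_1)(1-\eta\tau^9)}{(1-\eta\tau^{13})(1-\eta\tau^7)},\qquad g=\tau^9E_0.$$
The reflection in $v$ then gives
$$h'+f'=\frac{(1-\tau^{16})h+(\tau^7-\tau^9)g}{1-\tau^{14}}+\tau f.$$
Expand these as Laurent series in $\tau^{-1}$ with integer coefficients. We find $h=-\tau^{24}+O(\tau^{18})$, $f=O(\tau^{18})$ and $g=\tau^{31}+O(\tau^{15})$. Hence $h'+f'=-\tau^{24}+O(\tau^{20})$.

These series converge $p$-adically at $\tau^{-1}=p^{1/16}$, and the leading term strictly dominates there. So the algebraic number $h'+f'$ is non-zero, and therefore $U_+'\neq0$.

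*The constant $\omega'$ is non-zero.* Let $\mathbb E$ denote the average over $(\mathbb Z/8)^\times$, and let $w=\frac3{16}$. The reflection rules give
$$\omega'=\sum_{a,b}\omega_a(w)\ \mathbb E_d\big[\gamma_{ad}(w)\gamma_{ad}(3w)\chi_b(d)\big]\ \mathbb E_n\big[\chi_a(n)\gamma_{bn^*}(3w)\big].$$
For $a<0$, substitute $d\mapsto-d$ modulo $8$. Average over $\chi_{-1}(n)$ and over $n^*\bmod8$ separately. When $a<0$, each of these two steps produces a factor $\operatorname{sgn}b$, and the two factors cancel. Thus $\omega'=I_\infty I_2$, where, with $t_m=\kappa_m(w)\kappa_m(3w)$,
$$I_\infty=\sum_\pm C_\pm(w)\Gamma_\pm(w)C_\pm(3w)\Gamma_\pm(3w),$$
$$\begin{aligned}I_2={}&\kappa_-(w)\Big[\frac{t_1+t_5+2t_3}4\kappa_+(3w)+\frac{t_1+t_5-2t_3}4\kappa_3(3w)+\frac{t_1-t_5}2\kappa_2(3w)\Big]\\&+\kappa_+(w)\,t_2\,\kappa_-(3w).\end{aligned}$$

The number $I_\infty$ is a positive multiple of $1-2\sin\frac\pi{16}\sin\frac{5\pi}{16}>0$. To four decimals,
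$$(t_1,t_5,t_3,t_2)=(0.3493,\ 1.1545,\ 1.4142,\ 1.6818),$$
$$I_2=(-0.4568)(0.5337)+(0.7399)(0.2267)=-0.076\ldots$$
So $R'\ne0$, and Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

Mellin inversion gives
$$S(X)=\frac1{2\pi i}\int_{(2)}\frac{N(w)}{\zeta_2(2w)^2\zeta_2(4w)}\widetilde\Phi(w)X^w\,dw.$$
By [Ti, Theorem 9.7], every interval $(\nu,\nu+1)$ with $\nu$ large contains a height $T_\nu$ such that
$$|\zeta(\sigma+iT_\nu)|>T_\nu^{-C}\qquad(-1\le\sigma\le2).\tag{15}$$
Move the contour to $\Re w=\frac16+\varepsilon<\frac3{16}$, using the horizontal lines $\Im w=\pm T_\nu/2$.

By RH, $1/\zeta_2(4w)$ is holomorphic and polynomially bounded throughout this region. By RH and the functional equation, $1/\zeta_2(2w)$ is polynomially bounded on the new line. Since $\widetilde\Phi$ decays rapidly, the horizontal integrals tend to $0$ and the new vertical integral is $O(X^{1/6+\varepsilon})$.

The pole of $\zeta_2(4w)$ cancels the possible pole of $N$ at $\frac14$. The remaining poles give the stated terms. The degrees of $P_3$ and $P_4$ are exact by Theorem 1, because $\widetilde\Phi>0$ on the real axis. ∎

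## 7. Proof of Theorem 3

Assume GRH, and write $w=\sigma+it$. We prove an upper bound on the line $\sigma=\frac15$ and a mean value formula on a line to the right of $1$. These are incompatible unless there are poles in between.

### 7.1. An upper bound

**Lemma 9.** *For $\sigma=\frac15$ and $t\ge1$, we have $A(w)\Gamma_-(w)^{-2}\ll t^\varepsilon$.*

*Proof.* Let $\mathbf e=(-1;1,3,5,5,7,7,7,7)$, so that $\Im\mathbf u(w)=t\mathbf e$. Take the sequences of Lemma 8 at $(\frac12,w)$, and take $\Omega=t^{-3/10}\Omega_w$, which is bounded. For $\mathbf a\in\mathcal B$ put
$$M_t(\mathbf a)=|\Lambda(\mathbf u(w))|^{-1}\sup_{\mathbf b}|(\Lambda F)(\mathbf a+i\mathbf b)|\,e^{-|\mathbf b-t\mathbf e|^2},$$
$$\varphi(\mathbf a)=\limsup_{t\to\infty}\frac{\log^+M_t(\mathbf a)}{\log t}.$$
The function $\varphi$ is finite by Proposition 6. It is convex by the three-lines theorem, applied to $\Lambda F\exp\sum_j(u_j-ite_j)^2$. Hence it is continuous.

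Each linear factor of $\Lambda$, evaluated at $\mathbf a+i\mathbf b$, is $O(1+|\mathbf b-t\mathbf e|)$ times its absolute value at $\mathbf u(w)$. We can therefore bound $\varphi$ near the three points in (11), using the series of Proposition 6 and Lemma 5 with $C=\varepsilon$.

- At points of $B_1$ near $Q_1$, we have $\varphi=0$.
- At points of $\sigma_{\{0\}}B_3$ near $Q_2$, we have $\varphi\le\frac12+\varepsilon$. The reflection in $r_0$ costs $t^{1/2+\varepsilon}$. The reflection in $v_{\{0\}}$ costs no power of $t$, because $\Im v_{\{0\}}=0$ when $\mathbf b=t\mathbf e$.
- At points of $\sigma_{\{0,1\}}B_3$ near $Q_3$, there are three reflections, so $\varphi\le\frac32+\varepsilon$.

By (11) and continuity,
$$\varphi(\mathbf u(\tfrac15))\le\tfrac25\cdot\tfrac12+\tfrac15\cdot\tfrac32=\tfrac12.$$
So $N(w)\ll t^{4/5+\varepsilon}$. By RH and the functional equation, $\zeta_2(2w)^{-2}\zeta_2(4w)^{-1}\ll t^{-1/5+\varepsilon}$. Finally $|\Gamma_-(w)|^2\asymp t^{3/5}$. ∎

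### 7.2. A decomposition of A

Keep $x=p^{-s}$ and $z=p^{-w}$, and put
$$H^\circ(x,z)=\frac{\big(1-x^2z^2,\ x(1-z^2),\ z(1-x^2)\big)}{(1-x^2)(1-z^2)(1-px^2z^2)},\qquad\Delta=\frac{(x^2z^2,\ xz^2,\ 0)}{1-x^2}.$$
Here $H^\circ$ is the local factor of the Goldfeld–Hoffstein double series, and
$$H^A=(1-z^2)(1-px^2z^2)H^\circ+\Delta.$$
For $H^\circ$, with the single variable $r_0=s$, we have
$$U_\eta=\frac{1-\eta xz^2}{(1-z^2)(1-px^2z^2)},\qquad g=\frac z{(1-z^2)(1-px^2z^2)}.$$
Thus reflection in $s$ sends $H^\circ(x,z)$ to $H^\circ(1/(px),\sqrt p\,xz)$. The symmetric statements hold for $V_\eta$, $f$ and reflection in $w$.

For $m\in\mathcal D$, let $Z_m(s,w)=\mathcal Z(\chi_2(n),H_m)$, where $H_m$ equals $\Delta$ at $p\mid m$ and $H^\circ$ elsewhere. By the convexity bound, $(s-1)(w-1)(w'-1)Z_m$ is regular on each of the following regions:

1. $\{s>\frac14,\ w>2\}$, by (3);
2. $\{s>2,\ w'>2\}$, by (4);
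3. $\{s>2,\ w<-1\}$, by (3) with the variable $w'$, after reflection in $w$;
4. $\{s>\frac14,\ w'<-1\}$, by (4) with the variable $s$, after a further reflection in $w'$.

Consecutive regions overlap, and on each overlap the relevant double series converges absolutely. Write $Z_m(w)=Z_m(\frac12,w)$. By Lemma 4, $(w-1)^2Z_m(w)$ is entire and has polynomial growth in strips.

From now on $s=\frac12$. By the Lindelöf bound, the first formula converges for $\sigma>1$ and the fourth for $\sigma<0$. By Phragmén–Lindelöf, $Z_m(w)\ll(mt)^C$ for $t\ge1$ and bounded $\sigma$. For $\sigma>1$ we have
$$A(w)=\sum_{m\in\mathcal D}\ \sum_{(u,2m)=1}(\mu*\mu)(u)\,u^{-2w}Z_m(w).\tag{16}$$
On $\sigma=1+\varepsilon$, formula (3) writes $Z_m$ as a Dirichlet series whose terms have absolute sum $O(m^{-2})$.

We now expand the fourth formula. Put $q=1/p$ and $y=q/z$, and write
$$\frac{1-\eta z}{1-\eta y}=\psi_0+\eta\psi_1,\qquad\psi_0=\frac{1-q}{1-y^2},\qquad\psi_1=\frac{y-z}{1-y^2}.$$
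The two reflections act successively by
$$(h,f,g)\mapsto(\psi_0h+\psi_1g,\ \sqrt p\,zf,\ \psi_1h+\psi_0g),$$
$$(h,f,g)\mapsto(\psi_0h+\psi_1f,\ \psi_1h+\psi_0f,\ \sqrt p\,zg).$$
Denote the result by a star, and put $V^*_\eta=(h^*+\eta g^*)(1-\eta\sqrt q)$.

For $H^\circ$ we get
$$f^*=\frac y{(1-y^2)^2},\qquad V^*_\eta=\frac{1-\eta\sqrt q\,y^2}{(1-y^2)^2}.$$
For $\Delta$ we get
$$\Delta^*=\frac{z^2}{1-q}\big(q\psi_0^2+z\psi_1,\ \ q\psi_0\psi_1+z\psi_0,\ \ \sqrt q\,z\psi_1\big).$$
Expanded in descending powers of $z$, the entries of $\Delta^*$ have degree at most $4$. The coefficient of $z^{4-j}$ is $O((j+1)p^{-\max(0,j-2)})$. For both systems, $V_\eta^*$ is even in $z$ and $f^*$ is odd.

The twice reflected $\Omega$ is $\sum_a\omega_a(w)\gamma_{ad}(w)\chi_a(n)$. Since $\Gamma_+/\Gamma_-=i+O(e^{-t})$, we have
$$C_\pm\Gamma_\pm/\Gamma_-^2=\tfrac12(i-1)+O(e^{-t}).$$
Up to this error, $\Omega/\Gamma_-^2$ has an expansion $8^{-w}\sum_{j\ge0}c_j(n,d)2^{jw}$ with $c_j\ll(j+1)2^{-j}$. Exactly one of $\pm d$ is $3\bmod4$, so for every $d$,
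$$c_0(1,d)=\tfrac12(i-1)(2\sqrt2-2)=:c_*\ne0.$$

Multiplying out, we obtain, for $\sigma=-\varepsilon$ and $t\ge1$,
$$\frac{Z_m(w)}{\Gamma_-(w)^2}=\sum_{k\ge1}b_m(k)\Big(\frac k{8m^4}\Big)^w+O(m^Ce^{-t}),\qquad b_m(k)\ll(mk)^\varepsilon\frac{(k,m^2)}k.\tag{17}$$
The coefficient bound uses the parity statement: only one $n$ in (4) contributes to $b_m(k)$, namely the product of the odd primes dividing $k$ to an odd power. Its central $L$-values are $O(k^\varepsilon)$.

### 7.3. A mean value

Let $T$ be large, $Y=T^{7/8}$ and $L=T^{1/20}$. Choose $T_1\in[T/2,T/2+1]$ and $T_2\in[2T-1,2T]$ such that (15) holds at heights $2T_1$ and $2T_2$. For a prime $\ell\in(L,2L]$ put
$$\langle Z\rangle_\ell=\frac1{i\sqrt\pi\,Y}\int_{1+\varepsilon+iT_1}^{1+\varepsilon+iT_2}\frac{Z(w)}{\Gamma_-(w)^2}(8\ell^2)^we^{(w-iT)^2/Y^2}\,dw.$$

**Lemma 10.** *There is a constant $\mathfrak c\ne0$ such that $\langle A\rangle_\ell=\mathfrak c+o(1)$ as $T\to\infty$, uniformly in $\ell$.*

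*Proof.* Split (16) at $mu=M:=T^{3/4}$.

*The tail.* The part with $mu>M$ is a Dirichlet series whose terms have absolute sum $O(M^{-1+\varepsilon})$. By Stirling's formula, $\Gamma_-(w)^{-2}$ is a constant multiple of
$$t^{2\sigma-1}e^{2it\log(t/2\pi e)}(1+O(1/t)).$$
Apply the second derivative test to each term. The tail contributes $O(\ell^2T^{3/2+\varepsilon}/(YM))$.

*The terms with $mu\le M$.* Move to $\sigma=-\varepsilon$, insert (17), and extend the Gaussian integral to the whole line. With $k_0=m^4u^2/\ell^2$, this gives
$$\langle u^{-2w}Z_m\rangle_\ell=\sum_kb_m(k)(k/k_0)^{iT}e^{-Y^2\log^2(k/k_0)/4}+O(T^{-10}).$$
Terms with $|k/k_0-1|>T^\varepsilon/Y$ are negligible.

In the remaining terms write $k=jk'$ with $j=(k,m^2)$, so that $b_m(k)\ll T^\varepsilon/k'$. We have $k_0/j\in\ell^{-2}\mathbb Z$. Hence, for every $r>0$, only $O(\ell^2r)$ integers satisfy $0<|k'-k_0/j|\le r$. So the terms $k\ne k_0$ contribute $O(\ell^2T^\varepsilon/Y)$ for each pair $(m,u)$, and $O(\ell^2T^\varepsilon M/Y)$ in total.

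*The diagonal.* Put $b_m(k_0)=0$ if $k_0\notin\mathbb Z$. By (17), $b_m(k_0)\ll\ell^2(mu)^{-2+\varepsilon}$. So extending the diagonal sum to all $(m,u)$ costs $O(\ell^2M^{-1+\varepsilon})$. All the errors together are $O(\ell^2T^{-1/8+\varepsilon})=o(1)$.

An integral $k_0$ is an odd square. Thus only $n=1$ and the coefficient $c_0(1,d)=c_*$ contribute. As $c_*$ is independent of $d$, only $b=1$ occurs in (4). By multiplicativity and the linearity of reflection,
$$\sum_{m,u}(\mu*\mu)(u)\,b_m(k_0)=c_*\,\zeta_2(\tfrac12)\,[\mathcal V_\ell]_2\prod_{p\ne\ell}[\mathcal V_p]_0.$$
Here $\mathcal V_p$ is $V_+^*$ for the system $H^A$, and $[\,\cdot\,]_j$ is the coefficient of $z^j$. The reflection formulas give
$$(1+\sqrt q)\,\mathcal V_p=\frac{(1-q)^2(1+q-z^2)}{(1-y^2)^2}+\frac{q-z^2+\sqrt q\,(1-(2-q)z^2)}{1-y^2}.$$
Hence $[\mathcal V_p]_2\to-2$ as $p\to\infty$, and
$$(1+\sqrt q)[\mathcal V_p]_0=(1-q)^2(1+q-2q^2)+q-q^2+\sqrt q\,\big(1-(2-q)q^2\big).$$
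So $[\mathcal V_p]_0$ is positive and equals $1+O(p^{-2})$. The lemma follows with
$$\mathfrak c=-2c_*\zeta_2(\tfrac12)\prod_p[\mathcal V_p]_0.\qquad∎$$

### 7.4. Conclusion

Suppose $A$ has no pole on $\sigma=\frac14$ with $T/2\le t\le2T$. By Theorem 1, RH and (15), we may move the integral for $\sum_\ell\langle A\rangle_\ell$ to $\sigma=\frac15$, with negligible error. Lemmas 9 and 10 and the Cauchy–Schwarz inequality give
$$\frac L{\log L}\ll T^\varepsilon\Big(\frac1Y\int_{\mathbb R}\Big|\sum_{L<\ell\le2L}\ell^{2/5+2it}\Big|^2e^{-(t-T)^2/Y^2}dt\Big)^{1/2}\ll T^\varepsilon L^{9/10}.$$
The off-diagonal terms in the last integral are negligible because $Y>L^2$. For small $\varepsilon$ and large $T$ this inequality is false. So the required pole $w_0$ exists.

Let $\mathcal E(X)=S(X)-XP_1(\log X)-X^{1/3}P_2(\log X)$. The integral $\int_1^\infty\mathcal E(X)X^{-w-1}dX$ differs from $A(w)\widetilde\Phi(w)$ by a function holomorphic off the real axis. If $\mathcal E(X)=o(X^{1/4})$, the integral is $o(1/\xi)$ at $w=w_0+\xi$ as $\xi\downarrow0$. This is impossible when $\widetilde\Phi(w_0)\neq0$.

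Finally, fix one pole $w_0$, and choose $c_0>0$ with $|\Im w_0|\log(1+c_0)<\pi/2$. Then $\Re\widetilde\Phi(w_0)>0$ for every $\Phi$ supported in $[1,1+c_0]$. ∎
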